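# Limiting spectral laws for sparse random circulant matrices over non-abelian groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Beker determined the limiting eigenvalue distribution of a random Cayley digraph of fixed degree on a finite abelian group, and asked about non-abelian groups. We determine the limit for virtually abelian groups, and for wreath products $A\wr H$ with $H$ arbitrary and $A$ abelian of large exponent. This gives groups whose random Cayley digraphs obey the oriented Kesten–McKay law. For arbitrary finite groups we determine the limit after a vanishing diagonal perturbation; for $S_n$, size $\exp(-n^{1/10})$ suffices. We also construct Cayley digraphs of large girth with almost all eigenvalues zero. This disproves the determinant approximation conjecture for free groups.

## 1. Introduction

Fix $d\ge2$. For a finite group $G$ and $X_1,\dots,X_d\in G$, consider the $G$-circulant matrix
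$$(C\varphi)(g)=\sum_{i=1}^d\varphi(gX_i),\qquad \varphi\in\mathbb C^G .$$
Given groups $G_n$ with $|G_n|\to\infty$, let $C_n$ be this matrix for independent uniform $X_i\in G_n$. The $X_i$ are distinct with probability $1-o(1)$, so our limit theorems also apply to a uniform $0/1$ circulant with $d$ ones per row. Write $\mu_M$ for the empirical eigenvalue distribution of a matrix $M$.

### Previous results

For abelian $G_n$, Beker [5] proved that $\mathbb E\mu_{C_n}$ converges if and only if the order of a random element converges in law on $\mathbb N\cup\{\infty\}$. Convergence in probability holds if and only if the limiting order is a constant $m$. The limit is then the $d$-fold convolution $\eta_m^{*d}$ of the uniform law on the $m$-th roots of unity, or on the circle if $m=\infty$. His Problem 7.1 asks about non-abelian groups, particularly $S_n$. The difficulty is that $C_n$ is no longer normal.

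In the locally tree-like case the natural candidate is the *oriented Kesten–McKay law* $\kappa_d$, with density
$$\frac{d^2(d-1)}{\pi(d^2-|z|^2)^2}\,\mathbf 1_{|z|\le\sqrt d}.$$
Convergence to $\kappa_d$ is known for sums of Haar unitaries (Basak–Dembo [4]) and for uniform random regular digraphs (He–Huang [15]). Adamczak [1] treated eigenvalues of non-abelian circulants with dense Gaussian entries. A comparison with circular free models, for independent entries with a variance profile, appears in [21]. These results do not cover sparse Cayley digraphs. I know of no earlier sequence of groups for which $\mu_{C_n}\to\kappa_d$ was proved.

### New results

Let $F$ be the free group on $x_1,\dots,x_d$, and let $\mathcal N\subset\{0,1\}^F$ be the compact space of its normal subgroups. For $Q\in\mathcal N$, let $\beta_Q$ be the Brown measure of $x_1+\dots+x_d$ in the von Neumann algebra of $F/Q$ (see Section 2). Haagerup and Larsen [14, Example 5.5] showed that $\beta_{\{1\}}=\kappa_d$. Put
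$$Q_n=\{w\in F:w(X_1,\dots,X_d)=1\text{ in }G_n\}.$$
Convergence of $Q_n$ means local convergence of the labelled Cayley digraphs.

**Theorem 1.** *Assume one of the following.*

*(a) $G_n$ has an abelian subgroup of bounded index.*

*(b) $G_n$ has an abelian normal subgroup of index $N_n$, containing an element of order $q_n$ whose conjugates generate a copy of $(\mathbb Z/q_n)^{N_n}$, where*
$$q_n\text{ is prime and }q_n/N_n\to\infty,\quad\text{or}\quad q_n\text{ is a prime power and }q_n/N_n^4\to\infty.\tag{1}$$

*If $Q_n\to Q$ in distribution, then $\mu_{C_n}\to\beta_Q$ in distribution. In particular $\mathbb E\mu_{C_n}\to\mathbb E\beta_Q$, and $\mu_{C_n}$ has a deterministic limit in probability if and only if $\beta_Q$ is almost surely constant.*

By compactness, this identifies every subsequential limit. In (b) the quotient group is arbitrary.

**Corollary 2.**

*(i) If $G_n$ is abelian and the order of a random element converges in law, then $\mu_{C_n}$ converges in distribution. If the limiting order is a constant $m$, the limit is $\eta_m^{*d}$.*

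*(ii) Let $G_n=A_n\wr H_n=A_n^{H_n}\rtimes H_n$, where $A_n$ is abelian and has an element of order $q_n$ satisfying (1) with $N_n=|H_n|$. If the relation subgroup $R_n$ of $d$ random elements of $H_n$ converges in distribution to $R$, then $\mu_{C_n}\to\beta_{[R,R]}$ in distribution.*

*(iii) In (ii), if $H_n=S_n$, or the $H_n$ are non-abelian simple groups with $|H_n|\to\infty$, then $\mu_{C_n}\to\kappa_d$ in probability.*

Part (i) recovers Beker's two limit theorems and strengthens the first from expectation to distribution. Parts (ii) and (iii) answer his general question for these families.

**Theorem 3.** *Let $G_n$ be any finite groups with $Q_n\to Q$ in distribution. Let $\Theta_n$ be an independent diagonal matrix with independent entries uniform on the unit circle. There are positive $\varepsilon_n^*\to0$ such that, whenever $\varepsilon_n^*\le\varepsilon_n\to0$,*
$$\mu_{C_n+\varepsilon_n\Theta_n}\to\beta_Q\quad\text{in distribution}.$$
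*For $G_n=S_n$ the limit is $\kappa_d$, and one can take $\varepsilon_n^*=\exp(-n^{1/10})$.*

The regularisation theorems of Śniady [19] and Guionnet–Wood–Zeitouni [12] use dense Gaussian noise. Diagonal noise preserves sparsity, but does not regularise general matrices, as a Jordan block shows.

**Theorem 4.** *There is a decreasing chain of finite-index normal subgroups $Q^{(j)}\lhd F$ with trivial intersection such that $\beta_{Q^{(j)}}(\{0\})\to1$. Along it, the Fuglede–Kadison determinants of $1-x_1-\dots-x_d$ have limit superior at most $1$, whereas the determinant over $F$ exceeds $1$.*

So girth alone says nothing about convergence to $\kappa_d$, even for Cayley digraphs. Lück's determinant approximation conjecture [18, Question 13.52] was recently disproved for the Heisenberg group by Kammeyer [16], using an almost nilpotent element found by Boschheidgen. Theorem 4 disproves it for every free group of finite rank at least two. The deduction from nilpotence is Kammeyer's; the source of nilpotence is different.

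The main estimate is the following. A *phase* means a uniform random point of the unit circle, and $\sigma_1\le\sigma_2\le\cdots$ denote singular values.

**Theorem 5.** *Fix $w_1,\dots,w_D>0$. Let $H$ be a finite group, let $s_1,\dots,s_D\in H$, and let $\xi_{h,i}$ be independent phases. Put $(M\psi)(h)=\sum_iw_i\xi_{h,i}\psi(hs_i)$. Then, for $0<\eta\le1/2$,*
$$\mathbb E\frac1{|H|}\sum_j\log^+\frac{\eta}{\sigma_j(M)}=O\big(|\log\eta|^{-1/5}\big),$$
*with a constant depending only on $w_1,\dots,w_D$.*

In particular, the expected proportion of singular values below $\eta$ is $O(|\log\eta|^{-6/5})$. The classical determinant argument [8] gives exponent $-1$, which just fails to make the logarithm uniformly integrable.

The unperturbed problem for $S_n$ is not settled here, nor is the case of $A\wr H_n$ with $A$ fixed.

## 2. Logarithmic potentials

We use Girko's Hermitisation. Let $\Omega=\{|z|<d+1\}$. For an $N\times N$ matrix $M$ and $\eta\ge0$, put
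$$U_M^\eta(z)=\frac1{2N}\log\det\big((M-z)^*(M-z)+\eta^2\big).$$
This is increasing in $\eta$, and $U_M^0(z)=\int\log|z-w|\,d\mu_M(w)$. For matrices of norm at most $d+\frac12$ and $0<\eta\le1$, we have on $\Omega$
$$\|U_M^0\|_{L^2(\Omega)}=O(1),\qquad U_M^\eta\le O(1),\qquad |U_M^\eta-U_{M'}^\eta|\le\frac{\|M-M'\|}{2\eta}.\tag{2}$$
The last bound follows from Weyl's inequality for singular values.

For $Q\in\mathcal N$, let $a=\sum_i x_i$ act on $\ell^2(F/Q)$, let $\tau$ be the canonical trace, and put
$$U_Q^\eta(z)=\tfrac12\tau\log\big((a-z)^*(a-z)+\eta^2\big).$$
By Brown [7], $U_Q^0(z)=\int\log|z-w|\,d\beta_Q(w)$ for a unique probability measure $\beta_Q$ on $\{|w|\le d\}$. The matrix $C_n$ is a direct sum of copies of $a$ for $F/Q_n$. Hence $U_{C_n}^\eta=U_{Q_n}^\eta$ and $\mu_{C_n}=\beta_{Q_n}$.

**Lemma 6.** *Suppose $Q_n\to Q$ in distribution, and $M_n$ are random matrices of norm at most $d+\frac12$ with*
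$$\lim_{\eta\downarrow0}\limsup_{n\to\infty}\mathbb E\|U_{M_n}^0-U_{C_n}^\eta\|_{L^1(\Omega)}=0.$$
*Then $\mu_{M_n}\to\beta_Q$ in distribution.*

*Proof.* The $j$-th moment of $(a-z)^*(a-z)$ depends only on $z$ and the words of length at most $2j$ in $Q$. By polynomial approximation, $Q\mapsto U_Q^\eta\in L^1(\Omega)$ is continuous for $\eta>0$. By monotone convergence, $U_Q^\eta\to U_Q^0$ in $L^1(\Omega)$ for each $Q$. The standard approximation theorem [6, Theorem 3.2] now gives $U_{M_n}^0\to U_Q^0$ in distribution in $L^1(\Omega)$.

Each measure is $1/2\pi$ times the distributional Laplacian of its potential, and all are supported in a fixed compact subset of $\Omega$. The conclusion follows. ∎

## 3. Two lemmas on polynomials

Put $\Gamma=\sup_{\rho\in\mathbb C}\mathbb E|\xi-\rho|^{-1/2}<\infty$, where $\xi$ is a phase.

**Lemma 7.** *Let $P$ be a multi-affine polynomial evaluated at $m$ independent phases.*

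*(i) If the coefficient $c$ of $\xi_1\cdots\xi_m$ is nonzero, then $\mathbb E|c/P|^{1/2}\le\Gamma^m$.*

*(ii) For every coefficient $c$ of $P$, we have $\mathbb E\log|P|\ge\log|c|$.*

*Proof.* Write $P=P_0+\xi_1P_1$. Averaging over $\xi_1$ gives $\mathbb E_{\xi_1}|P|^{-1/2}\le\Gamma|P_1|^{-1/2}$. Jensen's formula gives $\mathbb E_{\xi_1}\log|P|=\log\max(|P_0|,|P_1|)$. Induct on $m$. ∎

The next lemma says that, after a diagonal similarity, all minors of a matrix are controlled by its principal minors. It is a variant of the capacity inequality of Anari and Oveis Gharan [3], proved by the method of Gurvits [13]. We write $t(S)=\sum_{i\in S}t_i$. Empty minors equal $1$.

**Lemma 8.** *For every complex $m\times m$ matrix $K$ and every $\varepsilon>0$,*
$$\inf_{t\in\mathbb R^m}\sum_{|S|=|T|}\varepsilon^{2|S|}|\det K_{S,T}|^2e^{t(T)-t(S)}\le(1+\varepsilon)^m\sum_S\varepsilon^{|S|}|\det K_{S,S}|^2.\tag{3}$$

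*Proof.* A polynomial is *stable* if it has no zero with all variables in the open upper half-plane. Positive rescaling of variables, identification of variables, differentiation and real specialisation each send a stable polynomial to a stable polynomial or to zero [20, Lemma 2.4].

By the Cauchy–Binet formula,
$$P_0(a,b):=\det\big(\operatorname{diag}(b)+K\operatorname{diag}(a)K^*\big)=\sum_{|S|=|T|}|\det K_{S,T}|^2\prod_{j\in T}a_j\prod_{j\notin S}b_j.$$
This is stable, since the matrix has positive definite imaginary part when all variables lie in the upper half-plane. Define
$$P_i=\frac{d}{ds}\Big|_{s=0}P_{i-1}\big|_{a_i=\varepsilon s,\ b_i=s}.$$
Each $P_i$ is multi-affine, has nonnegative coefficients and contains the monomial $\prod_{j>i}b_j$. It is therefore nonzero and stable. Also $P_m=\sum_S\varepsilon^{|S|}|\det K_{S,S}|^2$.

Fix positive values of the variables with index above $i$, and write
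$$P_{i-1}=p_{00}+p_{10}a_i+p_{01}b_i+p_{11}a_ib_i.$$
Then $P_i=p_{01}+\varepsilon p_{10}$ and $p_{01}>0$. For $\operatorname{Im}a_i>0$, the root in $b_i$ has imaginary part
$$\frac{(p_{00}p_{11}-p_{10}p_{01})\operatorname{Im}a_i}{|p_{01}+p_{11}a_i|^2}.$$
So stability forces $p_{00}p_{11}\le p_{10}p_{01}$. Setting $a_i=\varepsilon^2b_i$, we get
$$\inf_{b_i>0}\frac{P_{i-1}}{b_i}=p_{01}+\varepsilon^2p_{10}+2\varepsilon\sqrt{p_{00}p_{11}}\le p_{01}+\varepsilon^2p_{10}+\varepsilon(p_{01}+p_{10})=(1+\varepsilon)P_i.$$

Iterating, the infimum of $P_0/\prod_jb_j$ over $b_j>0$, with $a_j=\varepsilon^2b_j$, is at most $(1+\varepsilon)^mP_m$. The substitution $b_j=e^{t_j}/\varepsilon$ gives (3). ∎

## 4. Proof of Theorem 5

We compare the determinant with the minors of corank $k$. Lemma 8 bounds a weighted sum of those minors, with weights depending on $M$. Transitivity shows that fixed weights of this kind cannot decrease the expected logarithm of the sum. After rounding there are few possible weights, so concentration handles their dependence on $M$. Csikvári [9] uses transitivity for an analogous comparison of perfect and nearly perfect matchings.

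Constants in this section depend only on the $w_i$. By rescaling, assume $\sum_iw_i=1$, so that $\|M\|\le1$. By permuting columns, assume $s_1=1$. Then $M$ splits into identically distributed blocks indexed by the left cosets of $\langle s_1,\dots,s_D\rangle$. So we may assume that the $s_i$ generate $H$. Put $N=|H|$.

Let $\mathcal R$ and $\mathcal C$ be disjoint copies of $H$, indexing rows and columns. The edge $e=(h,i)$ joins $u(e)=h\in\mathcal R$ to $v(e)=hs_i\in\mathcal C$. This defines a connected $D$-regular bipartite multigraph with edge set $E$ of size $DN$.

The determinant of $M$ is multi-affine in the phases. Apply Lemma 7(i) to the phases $\xi_{h,1}$, whose product has coefficient $\pm w_1^N$. This shows that $M$ is almost surely invertible. By Jensen's inequality it also gives
$$\mathbb Ee^{\Lambda/2}=O(1),\qquad\text{where }\Lambda=-\tfrac1N\log|\det M|\ge0.\tag{4}$$

We will prove that, for $1\le k\le N$ and $\delta=k/N$,
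$$\mathbb E\sum_{j\le k}\log(1/\sigma_j)=O(N\delta^{1/4}).\tag{5}$$
For $x\in\mathbb R^{\mathcal R\sqcup\mathcal C}$ define
$$Z_j(x)=\sum_{\substack{I\subset\mathcal R,\ J\subset\mathcal C\\|I|=|J|=j}}|\det M_{I^c,J^c}|^2e^{x(I)-x(J)}.$$
This is unchanged by adding a constant to $x$. By Cauchy–Binet,
$$Z_k(0)\ge\prod_{j>k}\sigma_j^2=|\det M|^2\prod_{j\le k}\sigma_j^{-2}.\tag{6}$$

**Step 1: principal minors.** We use fractional moments, as in [2]. Define the $E\times E$ matrix $K_{e,f}=(M^{-1})_{v(e),u(f)}$. Adding $y_e$ to the entry $(u(e),v(e))$ of $M$, for each $e$, changes the determinant to
$$\det M\cdot\det(I+K\operatorname{diag}(y)).$$
Hence $\det M\det K_{S,S}$ is the mixed partial derivative of $\det M$ in the edge weights $w_i\xi_{h,i}$ indexed by $S$. It is zero or plus or minus a minor of $M$, so its modulus is at most $1$.

Conditioning on the phases outside $S$, Lemma 7(i) gives
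$$\mathbb E|\det K_{S,S}|^{1/2}\le\Gamma_1^{|S|},\qquad\Gamma_1=\Gamma/\min_i\sqrt{w_i}.$$
Put $Y=\sum_{S\subset E}\delta^{|S|}|\det K_{S,S}|^2$. Subadditivity of the fourth root gives $\mathbb EY^{1/4}\le(1+\Gamma_1\delta^{1/4})^{DN}$. We obtain
$$\mathbb E\log Y=O(N\delta^{1/4}),\qquad Y|\det M|^2\le(1+\delta)^{DN}.\tag{7}$$

**Step 2: weights of bounded variation.** Apply Lemma 8 with $\varepsilon=\delta$. Choose $t\in\mathbb R^E$ at which the sum on the left of (3) is at most $2e^{\delta DN}Y$. Set
$$x_u=\max_{e:\,u(e)=u}t_e\quad(u\in\mathcal R),\qquad x_v=\min_{e:\,v(e)=v}t_e\quad(v\in\mathcal C),$$
and fix an edge attaining the extremum at each vertex.

Given $I,J$ of equal size, let $T$ and $S$ consist of the chosen edges at $I$ and $J$ respectively. Distinct pairs $(I,J)$ give distinct pairs $(T,S)$. We have $t(T)-t(S)=x(I)-x(J)$, and Jacobi's identity gives
$$|\det K_{S,T}|=|\det M_{I^c,J^c}|/|\det M|.$$
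Therefore
$$\delta^{2j}Z_j(x)\le2e^{\delta DN}Y|\det M|^2\qquad(0\le j\le N).\tag{8}$$

Write $\nabla x(e)=x_{u(e)}-x_{v(e)}$. By construction $\nabla x\ge0$. Taking $j=N$ in (8) and using (7), we get the deterministic bound
$$\sum_e\nabla x(e)=D\big(x(\mathcal R)-x(\mathcal C)\big)=D\log Z_N(x)=O\big(N\log(2/\delta)\big).$$

**Step 3: rounding.** Let $\ell=\delta^{-3/4}$ and $y=\lfloor x/\ell+\alpha\rfloor$, using the same $\alpha\in[0,1)$ at every vertex. Then $\nabla y\ge0$. The average of $y$ over $\alpha$ is $x/\ell$, so some $\alpha$ gives $\sum_e\nabla y(e)\le V$, for a deterministic
$$V=O\big(N\delta^{3/4}\log(2/\delta)\big).$$
The values of $\ell y-x$ lie in an interval of length $\ell$, so
$$Z_k(\ell y)\le e^{k\ell}Z_k(x).\tag{9}$$

Subtract a constant so that $y$ vanishes at a fixed vertex. Let $\mathcal Y$ be the deterministic set of integer functions vanishing at that vertex, with $\nabla y\ge0$ and $\sum_e\nabla y(e)\le V$. By connectedness, $\nabla y$ determines $y$. Giving a nonnegative integer vector of sum $r$ the weight $(\delta/2)^r$ shows that
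$$|\mathcal Y|\le(2/\delta)^V(1-\delta/2)^{-DN},\qquad\text{so}\qquad\log|\mathcal Y|=O(N\delta^{1/2}).\tag{10}$$

**Step 4: symmetry.** For deterministic $x'$ put $f(x')=\mathbb E\log Z_k(x')$. This is finite by (4) and (6). It is convex, and invariant under the left action of $H$ on $\mathcal R\sqcup\mathcal C$. The average of the translates of $x'$ is constant on $\mathcal R$ and constant on $\mathcal C$. Convexity therefore gives
$$f(x')\ge f(0)+\delta\big(x'(\mathcal R)-x'(\mathcal C)\big).$$
In particular,
$$f(\ell y)\ge f(0)\qquad(y\in\mathcal Y).\tag{11}$$

**Step 5: concentration.** Fix $x'$ and all phases except one, $\xi$. Then $Z_k(x')$ is a nonnegative trigonometric polynomial of degree at most one. So it equals $c|1-\rho\xi|^2$ with $|\rho|\le1$ and, almost surely, $c>0$. Thus
$$W:=\log Z_k(x')-\mathbb E_\xi\log Z_k(x')=2\log|1-\rho\xi|.$$
This has mean zero, and $\mathbb E_\xi e^{|W|/3}$ is bounded by an absolute constant. Hence $\mathbb E_\xi e^{\lambda W}\le e^{O(\lambda^2)}$ for $|\lambda|\le1/4$.

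Reveal the phases one at a time. Each Doob martingale increment of $\log Z_k(x')$ is an average of the corresponding $W$ over the later phases. By Jensen's inequality it satisfies the same bound conditionally on the past. Hence
$$\mathbb E\exp\big(\lambda(f(x')-\log Z_k(x'))\big)\le e^{O(N\lambda^2)},$$
uniformly in $x'$. Put $\Xi=\max_{y\in\mathcal Y}\big(f(\ell y)-\log Z_k(\ell y)\big)$. Taking $\lambda=\delta^{1/4}/4$ and using (10), we get
$$\mathbb E\,\Xi\le\frac{\log|\mathcal Y|+O(N\lambda^2)}\lambda=O(N\delta^{1/4}).$$

**Step 6: conclusion.** Combine (11), (9) and (8). Almost surely,
$$f(0)\le\log|\det M|^2+\log Y+\Xi+k\ell+2k\log(1/\delta)+\delta DN+\log2.$$
Every term on the right after the first has expectation $O(N\delta^{1/4})$. Together with (6), this proves (5).

Now let $L=\log(1/\eta)$. For $L\le1$ the theorem follows from (4). Otherwise take $\theta=L^{-4/5}$ and $k=\lfloor\theta N\rfloor$, possibly zero. For $j>k$ we have $\log(1/\sigma_j)\le N\Lambda/(k+1)\le\Lambda/\theta$. Hence
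$$\frac1N\sum_j\log^+\frac\eta{\sigma_j}\le\frac1N\sum_{j\le k}\log\frac1{\sigma_j}+(\Lambda/\theta-L)_+.$$
By (4) and (5), the expectation is $O(\theta^{1/4}+\theta^{-1}e^{-\theta L/2})=O(L^{-1/5})$. ∎

## 5. Proofs of Theorem 1 and Corollary 2

Put $\Delta_\eta(M)=\int_\Omega(U_M^\eta-U_M^0)$ for $0<\eta\le1$. It is nonnegative, and bounded by (2). On an orthogonal direct sum it is the dimension-weighted average of its values on the blocks. By Lemma 6, it suffices to prove
$$\lim_{\eta\downarrow0}\limsup_{n\to\infty}\mathbb E\Delta_\eta(C_n)=0.\tag{12}$$

### Case (a)

If the index is at most $r$, every irreducible representation has dimension at most $r$. So $C_n$ splits into blocks $M$ of dimension $j\le r$. For such a block,
$$\det\big((M-z)^*(M-z)+\eta^2\big)\le|\det(M-z)|^2+O_r(\eta^2).$$
Use $s\log(1+x)\le x^s$ with $s=1/(2j)$, followed by the AM–GM inequality:
$$U_M^\eta(z)-U_M^0(z)\le O_r(\eta^{1/r})\,|\det(M-z)|^{-1/j}\le O_r(\eta^{1/r})\int\frac{d\mu_M(w)}{|z-w|}.$$
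Integrating over $\Omega$ proves (12).

### Twisted adjacency matrices

For a finite group $H$ of order $N$, elements $s_1,\dots,s_d\in H$, and unit complex numbers $\zeta_{h,i}$, define
$$(C(\zeta)\psi)(h)=\sum_i\zeta_{h,i}\psi(hs_i).$$

**Lemma 9.** *There is a function $\omega$, depending only on $d$, with $\omega(\eta)\to0$ as $\eta\downarrow0$ and the following property. If the $\zeta_{h,i}$ are independent, each uniform on some rotation of the $r$-th roots of unity, then*
$$\mathbb E\Delta_\eta(C(\zeta))\le\omega(\eta)+O\big(\sqrt{N/r}+1/(r\eta)\big).$$

*Proof.* Let $\xi_e=\zeta_e\exp(2\pi i\alpha_e/r)$, with $\alpha_e$ independent and uniform in $[0,1)$. The $\xi_e$ are independent phases, and $|\xi_e-\zeta_e|\le2\pi/r$.

First consider $C(\xi)$. Fix $z\ne0$ and multiply the rows of $C(\xi)-z$ by further independent phases. This preserves singular values and produces the matrix of Theorem 5 with weights $|z|,1,\dots,1$. Since
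$$\tfrac12\log(1+\eta^2/\sigma^2)\le\eta/2+\log^+(\sqrt\eta/\sigma),$$
that theorem gives
$$\sup_{H,\,s_1,\dots,s_d}\mathbb E\big[U_{C(\xi)}^\eta(z)-U_{C(\xi)}^0(z)\big]\to0\qquad(\eta\downarrow0).$$
The supremum is uniformly bounded on $\Omega$. Indeed, $\prod_h\xi_{h,1}$ has coefficient $\pm1$ in $\det(C(\xi)-z)$, so $\mathbb EU_{C(\xi)}^0(z)\ge0$ by Lemma 7(ii). Let $\omega(\eta)$ be the integral of the supremum over $\Omega$. Dominated convergence gives $\omega(\eta)\to0$.

By (2), $|U_{C(\xi)}^\eta-U_{C(\zeta)}^\eta|=O(1/(r\eta))$. To compare the potentials at $\eta=0$, replace $\zeta_e$ by $\xi_e$ one edge at a time. For each outcome, all the determinants involved are nonzero except at finitely many $z$.

At step $e$, the determinant is an affine function of the weight being changed, with coefficients independent of $(\zeta_e,\xi_e)$. If it is constant, nothing changes. Otherwise let $\rho$ be its root, and call the step *bad* if $|\xi_e-\rho|<4\pi/r$. This has probability $O(1/r)$. If the step is not bad, then
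$$\Big|\log\frac{|\zeta_e-\rho|}{|\xi_e-\rho|}\Big|\le\frac{4\pi}{r|\xi_e-\rho|}\le\Big(\frac{4\pi}{r|\xi_e-\rho|}\Big)^{1/2},$$
and the last expression has expectation $O(r^{-1/2})$.

Thus the event that none of the $dN$ steps is bad contributes $O(r^{-1/2})$ to $\mathbb E\int_\Omega|U_{C(\xi)}^0-U_{C(\zeta)}^0|$. For each $z$, its complement has probability $O(N/r)$. By Cauchy–Schwarz and the $L^2$ bound in (2), the complement contributes $O(\sqrt{N/r})$. ∎

**Lemma 10.** *Let $|H|=N$, where $(q,N)=(q_n,N_n)$ satisfies (1). Let $c_h$, $h\in H$, be independent and uniform in $\mathbb Z/q$, and put $T_{h,y}=c_{hy^{-1}}$. There are numbers $r_n$ with $r_n/N_n\to\infty$ such that, with probability $1-o(1)$, the image of $T$ contains $(q/r)(\mathbb Z/q)^H$ for some divisor $r\ge r_n$ of $q$.*

*Proof.* Write $T=\sum_gc_g\lambda(g)$, where $\lambda$ is the left regular representation. As a polynomial in any one $c_g$, the determinant of $T$ has degree $N$ and leading coefficient $\pm1$. If $q$ is prime, $T$ is therefore invertible with probability at least $1-N/q$. This handles the first alternative of (1), with $r_n=q$.

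For the second, let $q$ be a power of $p$. Lift the $c_g$ to independent Haar elements of $\mathbb Z_p$. Almost surely $T$ has an inverse $\sum_gc_g'\lambda(g)$ over $\mathbb Q_p$. Logarithmic differentiation of $\det T$ in $c_g$ gives
$$Nc'_{g^{-1}}=\operatorname{tr}(T^{-1}\lambda(g))=\sum_{j=1}^N\frac1{c_g-\alpha_j},$$
where the roots $\alpha_j\in\overline{\mathbb Q}_p$ depend only on the other coordinates.

For fixed $\alpha$, we have $\mathbb P(|c_g-\alpha|_p\le q^{-1/2})\le q^{-1/2}$. Also $|N|_p\ge1/N$. So with probability at least $1-N^2q^{-1/2}$,
$$1\le p^m:=\max_g|c_g'|_p\le N\sqrt q.$$
Then $p^mT^{-1}$ is integral, so the image of $T$ contains $p^m\mathbb Z_p^H$. Take $r=q/p^m$ and $r_n=\sqrt q/N$. ∎

### Case (b)

Drop the index $n$. Let $B$ be the abelian normal subgroup and $H=G/B$. Let $s_i$ be the image of $X_i$ in $H$, and choose coset representatives $t_h$.

The space $\mathbb C^G$ is the orthogonal sum, over $\chi\in\widehat B$, of the invariant subspaces
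$$\{\varphi:\varphi(bg)=\chi(b)\varphi(g)\text{ for all }b\in B,\ g\in G\}.$$
In the coordinates $\psi(h)=\varphi(t_h)$, this gives
$$C\cong\bigoplus_{\chi\in\widehat B}C(\zeta^\chi),\qquad\zeta^\chi_{h,i}=\chi(t_hX_it_{hs_i}^{-1}).\tag{13}$$
So $\mathbb E\Delta_\eta(C)=\mathbb E\Delta_\eta(C(\zeta^\chi))$, with $\chi$ uniform and independent of the $X_i$.

Let $b$ be the element in the hypothesis. Its conjugates $b_h=t_hbt_h^{-1}$ form a basis of a copy of $(\mathbb Z/q)^H$. Write $\chi(b_h)=\exp(2\pi ic_h/q)$. The $c_h$ are independent and uniform.

Take independent uniform vectors $a_1,\dots,a_d\in(\mathbb Z/q)^H$, and replace $X_i$ by
$$\Big(\prod_{y\in H}b_{y^{-1}}^{\,a_i(y)}\Big)X_i.$$
This preserves the joint law of the generators and $\chi$. It multiplies $\zeta_{h,i}^\chi$ by $\exp(2\pi i(Ta_i)_h/q)$, with $T$ as in Lemma 10.

Condition on $\chi$ and the original $X_i$. The vectors $Ta_i$ are then independent and uniform on the image of $T$. On the event of Lemma 10, condition also on their classes modulo $(q/r)(\mathbb Z/q)^H$. The edge weights now satisfy the hypothesis of Lemma 9. Since $\Delta_\eta$ is bounded and $r_n/N_n\to\infty$, we get
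$$\limsup_n\mathbb E\Delta_\eta(C_n)\le\omega(\eta).$$
This proves (12) and Theorem 1. ∎

### Proof of Corollary 2

(i) Given words $w_1,\dots,w_r$, put their abelianisations in Smith normal form. This gives
$$\mathbb P(w_1,\dots,w_r\in Q_n)=\prod_{j=1}^d\mathbb P(X_1^{e_j}=1),$$
with integers $e_j\ge0$ independent of $n$. These probabilities converge. By inclusion–exclusion, $Q_n$ converges in distribution. If the limiting order is $m$, then $F/Q$ is $(\mathbb Z/m)^d$, or $\mathbb Z^d$ for $m=\infty$. The Fourier transform gives $\beta_Q=\eta_m^{*d}$.

(ii) Hypothesis (b) holds with an element supported on one coordinate of $A_n^{H_n}$. It remains to identify the limit of $Q_n$.

For $R\in\mathcal N$, follow a word $w$ from the identity in the Cayley graph of $F/R$. Let $m_{h,i}$ be the net number of traversals of the edge $(h,i)$. The fundamental group of this graph is $R$, so $w\in[R,R]$ exactly when all $m_{h,i}$ vanish. This depends only on which subwords of $w$ lie in $R$. Hence $R\mapsto[R,R]$ is continuous.

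Write $X_i=(f_i,s_i)$, and compute the $m_{h,i}$ for $R_n$. As in the Magnus embedding,
$$w(X)=\Big(y\mapsto\sum_{h,i}m_{h,i}f_i(h^{-1}y),\ w(s)\Big).$$
If all $m_{h,i}$ vanish, then $w(X)=1$. Otherwise, given the $s_i$, the value at $y=1$ is a combination of independent uniform elements of $A_n$ with some coefficient $m$ satisfying $0<|m|\le|w|$. It vanishes with probability at most $1/|mA_n|\le|w|/q_n$. Thus $\mathbb P(w\in Q_n\triangle[R_n,R_n])\to0$ for each $w$, and $Q_n\to[R,R]$ in distribution.

(iii) We need $\mathbb P(w\in R_n)\to0$ for each $w\ne1$. For non-abelian simple groups this is known [10, 17]. For $S_n$ it follows from Lemma 11 below. ∎

## 6. Proof of Theorem 3

Fix a Cayley matrix $C$ of dimension $N$, a point $z$ outside its spectrum, and $0<\varepsilon\le1/2$. Put $K=(C-z)^{-1}$.

For this $K$, the sum on the left of (3) is convex in $t$, invariant under left translation by $G$, and invariant under adding constants. It is therefore minimised at $t=0$. Lemma 8 with parameter $\varepsilon^3$ gives
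$$\det(I+\varepsilon^6KK^*)\le(1+\varepsilon^3)^N\sum_S\varepsilon^{3|S|}|\det K_{S,S}|^2\le(1+\varepsilon)^{2N}\max_S\big|\varepsilon^{|S|}\det K_{S,S}\big|^2.$$
The numbers $\varepsilon^{|S|}\det K_{S,S}$ are the coefficients of the multi-affine polynomial $\det(I+\varepsilon K\Theta)$. Lemma 7(ii) yields
$$\mathbb E_\Theta U_{C+\varepsilon\Theta}^0(z)\ge U_C^{\varepsilon^3}(z)-\varepsilon.$$
On the other hand, (2) gives $U_{C+\varepsilon\Theta}^0\le U_C^\eta+\varepsilon/(2\eta)$. Combining the two,
$$\mathbb E\|U_{C_n+\varepsilon\Theta_n}^0-U_{C_n}^\eta\|_{L^1(\Omega)}\le\Phi_n(\eta)-\Phi_n(\varepsilon^3)+O(\varepsilon/\eta),\tag{14}$$
where $\Phi_n(t)=\mathbb E\int_\Omega U_{C_n}^t$.

For each $t>0$, we have $\Phi_n(t)\to\Phi(t):=\mathbb E\int_\Omega U_Q^t$. Also $\Phi(t)\downarrow\Phi(0)>-\infty$ as $t\downarrow0$. Choose $\varepsilon_n^*\to0$ so slowly that $\Phi_n((\varepsilon_n^*)^3)\to\Phi(0)$. Since $\Phi_n$ is increasing, the right side of (14) at $\varepsilon=\varepsilon_n$ has limit superior at most $\Phi(\eta)-\Phi(0)$. Lemma 6 proves the first assertion.

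For $S_n$ we use a standard girth estimate; compare [11].

**Lemma 11.** *Let $g=\lfloor n^{0.31}\rfloor$. With probability $1-o(1)$, no nontrivial reduced word of length at most $g$ vanishes on $d$ random elements of $S_n$.*

*Proof.* Fix such a word and expose $g$ trajectories. Each starts at an unseen point, follows the letters, and stops if it meets a point already seen. Since the word is reduced, every step exposes a new value of a permutation or its inverse. That value is uniform on at least $n-g^2$ points, of which at most $2g^2$ have been seen.

So each trajectory has a collision with conditional probability at most $2g^3/(n-g^2)=o(1)$. If the word vanishes, all $g$ trajectories have collisions. Sum over at most $(2d+1)^g$ words. ∎

Fix $z\in\Omega$. With $P=(a-z)^*(a-z)$, put
$$m_Q(t)=\partial_tU_Q^t(z)=t\,\tau\big((P+t^2)^{-1}\big).$$
For $Q=\{1\}$, the operator $\begin{pmatrix}0&a-z\\(a-z)^*&0\end{pmatrix}$ is a weighted adjacency operator on a tree. By invariance and traciality, every diagonal entry of its resolvent at $it$ equals $im_{\{1\}}(t)$.

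Delete an edge of weight $1$. The diagonal resolvent entries at its endpoints become $i\alpha$ and $i\alpha'$, with $\alpha,\alpha'>0$. The Schur complement formula gives
$$m_{\{1\}}(t)=\frac\alpha{1+\alpha\alpha'}=\frac{\alpha'}{1+\alpha\alpha'}.$$
Hence $\alpha=\alpha'$ and $m_{\{1\}}(t)\le1/2$.

On the event of Lemma 11, the moments of $P$ of order at most $g/2$ agree for $Q_n$ and $\{1\}$. Put $c=(2d+1)^2+1$. For $0<t\le1$, expand
$$(P+t^2)^{-1}=c^{-1}\sum_{j\ge0}\big(1-(P+t^2)/c\big)^j.$$
Bounding the terms with $j>g/2$ gives
$$m_{Q_n}(t)\le\tfrac12+t^{-1}e^{-gt^2/(2c)}.$$
For large $n$ this is at most $1$ on $[t_0,1]$, where $t_0=g^{-1/3}$. Since $t\,m_{Q_n}(t)$ is increasing, $m_{Q_n}(t)\le t_0/t$ for $t\le t_0$. Integrating,
$$U_{C_n}^\eta-U_{C_n}^{\varepsilon_n^3}\le\eta+3t_0\log(1/\varepsilon_n)=\eta+o(1)$$
when $\varepsilon_n\ge\exp(-n^{1/10})$. By (2), the exceptional event of Lemma 11 contributes $o(1)$ to (14). Lemma 6 completes the proof. ∎

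## 7. Proof of Theorem 4

Let $K$ be a finite group and $s_1,\dots,s_d\in K$. A *layer* is an operator
$$(Tv)(h)=\sum_iu_{h,i}v(hs_i)$$
on $\mathbb C^K$, where each $u_{h,i}$ is a sixth root of unity. The following descent is modelled on Ducci's game of repeated absolute differences.

**Lemma 12.** *Some finite product of layers is zero.*

*Proof.* Let $\mathcal O=\mathbb Z[e^{i\pi/3}]$, and take nonzero $a,b\in\mathcal O$. At least two sixth roots $u$ make the angle between $a$ and $ub$ at least $2\pi/3$. For these,
$$|a+ub|^2\le|a|^2+|b|^2-|a||b|\le\max(|a|,|b|)^2.$$
At least one of them gives a nonzero sum, and at least one gives strict inequality.

Adding terms one at a time, any nonempty list of nonzero elements of $\mathcal O$ can be rotated by sixth roots to have a nonzero sum of modulus at most their maximum modulus. If there are at least two terms, we can instead make the modulus strictly smaller than that maximum, allowing the sum to vanish.

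Let $0\ne v\in\mathcal O^K$ have support $S$. There are two cases.

- The sets $Ss_i^{-1}$ are not all equal. Choose a layer with $\|Tv\|_\infty\le\|v\|_\infty$ and $\operatorname{supp}Tv=\bigcup_iSs_i^{-1}$. The support grows in size.
- The sets $Ss_i^{-1}$ are all equal. Each sum defining $Tv$ then has either $0$ or $d$ nonzero terms, so some layer gives $\|Tv\|_\infty<\|v\|_\infty$.

The first case cannot occur $|K|$ times in succession, and $\|v\|_\infty^2$ is an integer. So some product of layers kills $v$.

Layers preserve $\mathcal O^K$. Kill the first basis vector, then the image of the second, and so on. ∎

Let $R_0\lhd F$ have finite index, and let $s_i$ be the image of $x_i$ in $K=F/R_0$. For an integer $L\ge1$, let $R$ be the kernel of
$$F\to K\times\mathbb Z/L,\qquad x_i\mapsto(s_i,1).$$
Put $Q=R^6[R,R]$. This is a finite-index normal subgroup of $F$ contained in $R_0$.

Apply the decomposition (13) to $G=F/Q$ and $B=R/Q$. A labelling $\zeta$ of the edges of the Cayley graph of $F/R$ by sixth roots of unity has a holonomy character in $\widehat B$, obtained by multiplying labels along closed paths. The labelling $\zeta^\chi$ has holonomy $\chi$. So holonomy is a surjective homomorphism from labellings to $\widehat B$. Labellings with equal holonomy give diagonally conjugate matrices. Hence the proportion of nilpotent blocks in (13) equals the probability that a uniformly random labelling gives a nilpotent matrix.

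The digraph on $K\times\mathbb Z/L$ is a disjoint union of copies of this Cayley graph. Its randomly labelled adjacency matrix is block cyclic, with $L$ independent random layers. As $L\to\infty$, the sequence from Lemma 12 occurs among consecutive layers with probability tending to one. When it occurs, the $2L$-th power of the matrix is zero, and so each component is nilpotent.

Thus, for any $\gamma>0$, a large $L$ makes a proportion at least $1-\gamma$ of the blocks in (13) nilpotent. In particular $\beta_Q(\{0\})\ge1-\gamma$.

Take finite-index normal subgroups $F_j\lhd F$ with trivial intersection, and put $Q^{(0)}=F$. Applying the construction with $R_0=Q^{(j-1)}\cap F_j$ and $\gamma=1/j$ gives the chain $Q^{(j)}$.

Over a finite group $G$, the Fuglede–Kadison determinant in the sense of [18] is the product of the nonzero singular values, raised to the power $1/|G|$. On each nilpotent block, $I-C$ has determinant $1$. On the other blocks its singular values are at most $d+1$. So the determinant over $F/Q^{(j)}$ is at most $(d+1)^{1/j}$.

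Over $F$, rotation invariance of $\kappa_d$ shows that the logarithm of the determinant is
$$U_{\{1\}}^0(1)=\int\log^+|w|\,d\kappa_d(w)>0.\qquad∎$$

**Remark.** Theorem 1 needs some hypothesis on the groups even though its generators are random. The following example adapts Boschheidgen's, described in [16].

Take $d=2$ and the Heisenberg group over $\mathbb Z/q$, with $q=2^n$. Faithful central characters account for half of the regular representation. There, an element $X$ with superdiagonal entries $(a,b)$ satisfies $X^q=(-1)^{ab}$.

With probability $1/4$, one of $X_1,X_2$ has superdiagonal $(1,1)$ modulo $2$ and the other has $(1,0)$ or $(0,1)$. Their commutator then acts by a primitive $q$-th root of unity. The quantum binomial theorem gives $(X_1+X_2)^q=X_1^q+X_2^q=0$ on this half, so $\mu_{C_n}(\{0\})\ge1/2$. This condition is closed under weak limits.

However, for any subsequential limit $Q$, the element $x_1^{-1}x_2$ almost surely has infinite order in $F/Q$. Then $U_Q^0(0)=\mathbb E\log|1+\xi|=0$, so $\beta_Q(\{0\})=0$. Hence $\mu_{C_n}$ does not converge to $\beta_Q$ along that subsequence.
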